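\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\HH}{\mathbb H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fs}{\mathfrak s}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
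\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\loc}{loc}
\numberwithin{equation}{section}

\title[Intertwining operators on Arthur packets]{Intertwining operators and the local intertwining relation for microlocal Arthur packets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We establish the local theory of intertwining operators for microlocal Arthur packets of reductive $p$-adic groups. We bound the poles of the standard operators on every member of a packet by an explicit factor attached to the Arthur parameter. In particular, Arthur's normalized operators are holomorphic on the closed positive chamber. Their images there are semisimple and lie in the expected microlocal packet. On the unitary axis we prove Arthur's local intertwining relation: the self-intertwining operators are given by microlocal monodromy. The proofs are local and uniform in the group. They assume a categorical form of the Kazhdan--Lusztig hypothesis, which we verify for all unramified Arthur parameters of inner forms of unramified simple adjoint groups, including the exceptional ones.
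\end{abstract}
\maketitle

\section{Introduction}

Arthur packets have two roles in the theory of automorphic forms. Their characters satisfy endoscopic identities, and their members are the local data from which Eisenstein series are built. The second role imposes conditions on intertwining operators. Arthur normalizes these operators by factors that depend only on the parameter $\psi$, and conjectures that the resulting self-intertwining operators are computed by the centralizer of $\psi$ \cite[\S7]{Art89}. This is the \emph{local intertwining relation}, a central local theorem in the endoscopic classification for classical groups \cite{Art13,AGIKMS}. A member of the packet need not have Langlands parameter $\phi_\psi$, so even the finiteness of the normalized operators requires proof.

For a general group, the candidates for Arthur packets are the microlocal packets of \cite{ABV,Vog,CFMMX}. Ciubotaru and Okada \cite{CO} characterize their stable distributions and compute them for exceptional groups. Cunningham, Hazeltine, Liu, Lo, Ray and Xu \cite{CHLLRX} derive their endoscopic character identities from the tempered ones and the Kazhdan--Lusztig hypothesis. These results concern virtual characters, which do not determine intertwining operators. In this paper we show that the microlocal geometry also governs the operators.

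\medskip

Let $G$ be a quasi-split reductive group over a $p$-adic field $F$. We consider representations of all its pure inner forms together. Let $P,P'$ be parabolic subgroups with Levi factor $M$, and let $T$ be the identity component of $Z(M^\vee)^{W_F}$. Its Lie algebra $\ft$ parametrizes unramified twists $\pi\mapsto\pi_\lambda$. Write
$$
\cJ_{P'|P}(\pi,\lambda):I_P(\pi_\lambda)\longrightarrow I_{P'}(\pi_\lambda)
$$
for the standard intertwining operator. Given an Arthur parameter $\psi$ of $M$, decompose
$$
\fn_P^\vee\cap\fn^\vee_{\overline{P'}}=\bigoplus_i\mu_i\boxtimes\rho_i\boxtimes\Sym^{a_i}\boxtimes\Sym^{b_i}
$$
into irreducible representations of $T\times W_F\times\SL_2\times\SL_2$, with Arthur's $\SL_2$ last. Put
$$
L^\flat_{P'|P}(\lambda)=\prod_iL\bigl(\mu_i(\lambda)+\tfrac{a_i-b_i}2,\rho_i\bigr),\qquad
L^\sharp_{P'|P}(\lambda)=\prod_iL\bigl(\mu_i(\lambda)+\tfrac{a_i+b_i}2+1,\rho_i\bigr).
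$$
Arthur's normalized operator is
\begin{equation}\label{eq:R}
R_{P'|P}(\pi,\lambda)=\varepsilon(0)\frac{L(1)}{L(0)}\,\cJ_{P'|P}(\pi,\lambda)
=\varepsilon(0)\frac{L^\sharp_{P'|P}(\lambda)}{L^\flat_{P'|P}(\lambda)}\,\cJ_{P'|P}(\pi,\lambda).
\end{equation}
Here $L(s)$ and $\varepsilon(s)$ are the local factors of the twisted parameter $\phi_{\psi,\lambda}$ on the space above, and the second equality is a telescoping product.

Let $\Pi^G_\phi$ be the direct sum of the members of the microlocal packet of $\phi$, each taken with its microlocal multiplicity. Put $\Pi_\psi=\Pi_{\phi_\psi}$. The three theorems below hold under Hypothesis~\ref{hyp}. By Proposition~\ref{prop:unip}, \emph{they are unconditional when $G$ is simple, adjoint and unramified and $\psi$ is unramified}.

\begin{theorem}[Poles]\label{thm:poles}
For every constituent $\pi$ of $\Pi^M_\psi$, the operator
$$
L^\flat_{P'|P}(\lambda)^{-1}\cJ_{P'|P}(\pi,\lambda)
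$$
is entire. Hence $R_{P'|P}(\pi,\lambda)$ is holomorphic wherever $\operatorname{Re}\mu_i(\lambda)>-1$ for all $i$. This region contains the closed positive chamber.
\end{theorem}

Residues of Eisenstein series are formed from the images of these operators. The next theorem places the images in the packets that Arthur's conjectures require.

\begin{theorem}[Images and induction]\label{thm:image}
Suppose that $L^\sharp_{\overline P|P}$ is finite at $\lambda$, as it is on the closed positive chamber.
\begin{enumerate}
\item For every constituent $\pi$ of $\Pi_\psi^M$, the image of $R_{\overline P|P}(\pi,\lambda)$ is semisimple, possibly zero. All its constituents belong to $\Pi^G_{\phi_{\psi,\lambda}}$.
\item Suppose that $L^\sharp_{P|\overline P}$ is also finite at $\lambda$, as it is for imaginary $\lambda$. Then $R_{\overline P|P}(\pi,\lambda)$ is invertible, and
$$
I_P\bigl((\Pi_\psi^M)_\lambda\bigr)\simeq\Pi^G_{\phi_{\psi,\lambda}}.
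$$
\end{enumerate}
\end{theorem}

The centralizer $S_\psi=Z_{G^\vee}(\psi)$ acts on the multiplicity spaces of $\Pi^G_\psi$ by normalized microlocal monodromy. An element $u\in S_\psi$ normalizing $T$ also determines a Weyl element $w$ of $M$. After extending $\Pi^M_\psi$ to $w$, it therefore gives a normalized self-intertwining operator $R_P(u,\psi)$ of $I_P(\Pi_\psi^M)$.

\begin{theorem}[Local intertwining relation]\label{thm:lir}
Under the isomorphism $I_P(\Pi^M_\psi)\simeq\Pi^G_\psi$, the operator $R_P(u,\psi)$ is the action of $u$.
\end{theorem}

The precise statement is Theorem~\ref{thm:lirfull}. The geometry determines the extension to $w$ up to one scalar for each cuspidal support, and we choose these scalars independently of $\psi$. For Iwahori-spherical representations of split groups we prove that the choice is Arthur's Whittaker normalization. For a nongeneric cuspidal support we do not compare the scalar with an independently defined one. There the assertion is that a single scalar works for all members of all packets concerned, tempered or not.

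\medskip

For general linear groups, holomorphy is due to M\oe glin and Waldspurger \cite{MW}. For classical groups, M\oe glin proved holomorphy on the positive chamber and described the images, using her explicit construction of the packets \cite{Moe10,Moe11}. For tempered generic $\pi$, Theorem~\ref{thm:poles} is the property studied by Casselman and Shahidi \cite{CS}. The intertwining relation for quasi-split classical groups is proved in \cite{Art13,AGIKMS}, and for inner forms of $\GL_N$ in \cite{AKMS}, in both cases with global methods. The equality of characters underlying Theorem~\ref{thm:image}(2) is the Levi case of the fixed point formula of \cite{ABV,CHLLRX}. We know of no earlier treatment of the operators on general nontempered packets of exceptional $p$-adic groups.

The main geometric observation is the following. An Arthur parameter gives a commuting pair $(x,y)$ of nilpotent elements. The operator $\cJ$ is a retraction of the unit of Bernstein's second adjunction. After taking vanishing cycles, this unit becomes a Gysin map on the variety of parabolic subalgebras containing both $x$ and $y$. Its denominator is the Euler class of the simultaneous centralizer of $x$ and $y$ in the nilradical, and this class is $1/L^\flat$ up to a unit.

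For $y=0$, such localization arguments go back to Kazhdan--Lusztig and Ginzburg \cite{KL,CG}. The comparison of two hyperbolic restrictions through the fixed locus is modelled on geometric $R$-matrices \cite{MO,Nak}. See \cite{Dro} for a related use of hyperbolic restriction and characteristic cycles.

\medskip

Section~\ref{sec:setup} fixes the geometric setting and the hypothesis. Sections~\ref{sec:poles}, \ref{sec:image} and~\ref{sec:lir} prove the three theorems in turn. Section~\ref{sec:unip} verifies the hypothesis for unipotent representations.

\section{Parameters, modules, and microlocal packets}\label{sec:setup}

\subsection{Graded geometry}
Fix a bounded parameter $\tau:W_F\to{}^LM$. Put $J=Z_{G^\vee}(\tau)$, a possibly disconnected reductive group containing $T$. Its Lie algebra decomposes as
$$
\fj=\fu\oplus\fm\oplus\fn,\qquad \fm=\fj^T,\qquad\fn=\fj\cap\fn_P^\vee,\qquad\fu=\fj\cap\fn^\vee_{\overline P}.
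$$
A real semisimple element $\sigma\in\fm$ defines the infinitesimal parameter $\chi_\sigma=\tau\,|\cdot|^\sigma$. For a $\sigma$-stable subspace $\fs\subset\fj$, let $\fs(i)$ be the $i$-eigenspace of $\ad\sigma$. Superscripts denote centralizers. Set
$$
H=Z_J(\sigma),\qquad V=\fj(1),\qquad H_M=Z_H(T),\qquad V_M=\fm(1).
$$
These are the parameter varieties of $G$ and $M$ at $\chi_\sigma$, with their groups. Our grading is half of the one in \cite{CO}.

A nondegenerate invariant form $\langle\ ,\ \rangle$ identifies $\fj(-i)$ with $\fj(i)^*$ and $\fu$ with $\fn^*$. The singular support of an $H$-equivariant complex on $V$ consists of commuting pairs in $\fj(1)\times\fj(-1)$. For a perverse sheaf $\cP$ and an orbit $C$, let $m_C(\cP)$ be the multiplicity of the conormal bundle of $C$ in the characteristic cycle.

\subsection{Modules and packets}
Let $\mathcal S(V)$ be the category of finite direct sums of shifts of simple $H$-equivariant perverse sheaves. Its morphisms are $\Hom^*(\cF,\cF')=\bigoplus_j\Hom(\cF,\cF'[j])$, taken in the equivariant derived category.

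A \emph{module} is a linear functor from $\mathcal S(V)$ to finite-dimensional vector spaces which kills the morphisms of sufficiently large degree between perverse sheaves. Equivalently, it is a nilpotent module over the Ext algebra of the simple perverse sheaves. Denote the category of modules by $\Mod(V)$. Its simple objects $L_\cP$ are indexed by the simple perverse sheaves, and $\dim X(\cP)$ is the multiplicity of $L_\cP$ in $X$. A module is semisimple exactly when it kills all morphisms of positive degree between perverse sheaves.

Regard $y\in\fj(-1)$ as a function on $V$. Let $\varphi_y$ be the vanishing cycle functor, normalized to preserve perversity. The complex $\varphi_y\cF$ is $H^y$-equivariant and is supported on $V^y$. For a commuting pair $(x,y)$ define the graded module
\begin{equation}\label{eq:X}
X_{x,y}(\cF)=H^*(i_x^!\varphi_y\cF).
\end{equation}

Call the pair \emph{rigid} if both maps
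$$
\ad x:\fj^y(0)\to\fj^y(1),\qquad \ad y:\fj^x(0)\to\fj^x(-1)
$$
are surjective. Put $C=Hx$. For a rigid pair, the orbit of $(x,y)$ is dense in $T_C^*V$, so it meets no other conormal closure. The orbit $H^yx$ is open in $V^y$. The function $y|_C$ is Morse--Bott at $x$, with nondegenerate Hessian on
\begin{equation}\label{eq:hess}
\mathcal Q=[\fj(0),x]/V^y.
\end{equation}
For perverse $\cP$, the complex $\varphi_y\cP$ is thus a shifted local system on $V^y$ near $x$, of rank $m_C(\cP)$; see \cite[\S7]{CFMMX} and \cite{CHLLRX}. So $X_{x,y}(\cP)$ lies in one degree, independent of $\cP$, and
\begin{equation}\label{eq:packet}
X_{x,y}\simeq\bigoplus_\cP L_\cP^{\oplus m_C(\cP)}.
\end{equation}

The stabilizer of $(x,y)$ acts on $X_{x,y}$. It acts on the line $X_{x,y}(\IC(C,1))$ through its determinant on $\mathcal Q$. The \emph{normalized} action is the twist by this quadratic character, as in the functor $\mathrm{NEvs}$ of \cite{CFMMX}. We write $X^M_{x,y}$ for the analogous module on $V_M$.

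\subsection{Arthur pairs}
Let $\psi$ be an Arthur parameter of $M$ with $\psi|_{W_F}=\tau$. Let $(e_i,h_i,f_i)$, $i=1,2$, be its commuting triples in $\fm$. For a real point $\lambda_0\in\ft$, put
\begin{equation}\label{eq:pair}
x=e_1,\qquad y=f_2,\qquad \nu=\tfrac12(h_1+h_2),\qquad\sigma=\nu+\lambda_0.
\end{equation}
Then $C=Hx$ is the orbit of $\phi_{\psi,\lambda_0}$. Only real points need to be considered, because an imaginary twist can be absorbed into $\tau$.

\begin{lemma}\label{lem:pair}
The pair $(x,y)$ is rigid for $M$. Moreover:
\begin{enumerate}
\item If $L^\sharp_{\overline P|P}$ is finite at $\lambda_0$, then $\exp\fu^y(0)$ is transitive on $x+\fu^y(1)$, and $\exp\fn^x(0)$ is transitive on $y+\fn^x(-1)$.
\item If $L^\sharp_{P|\overline P}$ is also finite at $\lambda_0$, then $(x,y)$ is rigid for $G$.
\item Near $\lambda=0$, the function $L^\flat_{\overline P|P}(\lambda_0+\lambda)^{-1}$ is a unit times $\det(\ad\lambda\mid\fn^{x,y}(0))$.
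\end{enumerate}
\end{lemma}
\begin{proof}
For $\fs=\fu,\fm,\fn$, the cokernels of $\ad x:\fs^y(0)\to\fs^y(1)$ and $\ad y:\fs^x(0)\to\fs^x(-1)$ are $\fs^{f_1,f_2}(1)$ and $\fs^{e_1,e_2}(-1)$. They vanish for $\fs=\fm$, since $\nu$ is nonpositive on lowest weight vectors and nonnegative on highest weight vectors.

For real $s$, the factor $L(s,\rho_i)$ has a pole only if $s=0$ and $\rho_i$ is trivial, and the pole is simple. The summands with trivial $\rho_i$ make up $\fn$. In such a summand, the vector killed by $e_1,e_2$ has $\sigma$-weight $\mu_i(\lambda_0)+(a_i+b_i)/2$. The vector killed by $e_1,f_2$ has weight $\mu_i(\lambda_0)+(a_i-b_i)/2$. This proves (3).

It also shows that the condition in (1) means $\fn^{e_1,e_2}(-1)=0$, or dually $\fu^{f_1,f_2}(1)=0$. The two orbits in (1) are then open. They are closed because they are orbits of unipotent groups on affine spaces. Exchanging $\fn$ and $\fu$ gives the remaining surjectivity in (2).
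\end{proof}

\subsection{Induction and hyperbolic restriction}
Put $Q=H_M\exp\fu(0)$ and $V_Q=V_M\oplus\fu(1)$. Let $i:V_Q\to V$ be the inclusion and $\pr:V_Q\to V_M$ the projection. Define
$$
\Res=\Res_P=\pr_*i^!,\qquad\Res'=\Res'_P=\pr_!i^*.
$$
Let $p:\widetilde V=H\times_QV_Q\to V$ be the action map, which is proper. For a complex $\cF$ on $V_M$, let $\widetilde\cF$ be the equivariant complex on $\widetilde V$ whose restriction to $V_Q$ is $\pr^*\cF$. Put $\Ind\cF=p_*\widetilde\cF$. By the decomposition theorem, $\Ind$ preserves semisimple complexes. With $d_0=\dim\fn(0)$ and $d_1=\dim\fu(1)$, there are adjunctions
\begin{equation}\label{eq:adj}
\Res'[2d_1]\ \dashv\ \Ind\ \dashv\ \Res[2d_0].
\end{equation}

We use three standard facts.
\begin{enumerate}
\item[(H1)] The complex $\Res\cF$ is the $*$-restriction of $i^!\cF$ to $V_M$. One has $\Res_P\simeq\Res'_{\overline P}$, and these functors preserve semisimple complexes \cite{Bra}.
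\item[(H2)] For a $T$-invariant function $f$ on a $T$-module, the base change maps $\varphi_f\Res\to\Res\varphi_f$ and $\Res'\varphi_f\to\varphi_f\Res'$ are isomorphisms on $T$-equivariant complexes. The same holds for nearby cycles \cite{Ric,Nak}.
\item[(H3)] If a space has a nowhere vanishing equivariant map to a representation $E$, then the Euler class $\eu(E)$ vanishes in its equivariant cohomology. It therefore acts by zero on every equivariant complex on that space.
\end{enumerate}
For the torus $T$, we identify $\eu(E)$ with the polynomial $\det(\lambda\mid E)\in\CC[\ft]$.

The torus $T$ is central in $H_M$ and acts trivially on $V_M$. Pullback along the multiplication map $H_M\times T\to H_M$ gives a map from $\Hom^*(\cF,\cF')$ to $\Hom^*(\cF,\cF')\otimes\CC[\ft]$. This defines the twist $X\otimes D$ of a module $X\in\Mod(V_M)$ by a $\CC[\ft]$-module $D$. In particular,
\begin{equation}\label{eq:family}
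X_T(\cF):=H_T^*(i_x^!\varphi_y\cF)=\bigl(X^M_{x,y}\otimes\CC[\ft]\bigr)(\cF)\qquad(\cF\in\mathcal S(V_M)).
\end{equation}

\subsection{The hypothesis}
Assume given an enhanced local Langlands correspondence for $G$ and its Levi subgroups, compatible with conjugation and unramified twists. Write $\pi_\cP$ for the representation attached to $\cP$. Let $\Rep_\sigma(G)$ be the category of finite length representations whose constituents have infinitesimal parameter $\chi_\sigma$. We assume that this condition depends only on the cuspidal supports of the constituents.

A finite-dimensional $\CC[\ft]$-module $D$ supported at $0$ is an infinitesimal family of unramified characters. It therefore also twists representations of $M$.

\begin{hypothesis}[Categorical Kazhdan--Lusztig hypothesis]\label{hyp}
For real semisimple $\sigma\in\fm$ there are linear equivalences
$$
E^G_\sigma:\Mod(V)\to\Rep_\sigma(G),\qquad E^M_\sigma:\Mod(V_M)\to\Rep_\sigma(M)
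$$
taking $L_\cP$ to $\pi_\cP$, together with natural isomorphisms as follows.
\begin{enumerate}
\item \emph{Twists.} $E^M_{\sigma+\lambda}(X)\simeq E^M_\sigma(X)_\lambda$ for real $\lambda$, and $E^M_\sigma(X\otimes D)\simeq E^M_\sigma(X)\otimes D$ for $D$ as above.
\item \emph{Conjugation.} $E^G_{\Ad(u)\sigma}(u_*X)\simeq E^G_\sigma(X)$ for $u\in N_J(T)$.
\item \emph{Induction.} $I_P(E^M_\sigma X)\simeq E^G_\sigma(X\circ\Res_P)$.
\end{enumerate}
We require this for all unitary unramified twists of $\tau$, for all $P$ with Levi factor $M$, and with $G$ replaced by any Levi subgroup containing $M$.
\end{hypothesis}

No compatibility among these isomorphisms is required, and nothing is assumed about intertwining operators or Plancherel measures. By \eqref{eq:packet}, $E^M_\nu(X^M_{x,y})=\Pi^M_\psi$.

\subsection{Generic intertwining operators}\label{subsec:generic}
Let $r$ be the normalized Jacquet functor for $\overline P$. Then $I_P\dashv r\dashv I_{\overline P}$. The unit $\eta:\Pi\to rI_P(\Pi)$ is the inclusion of the piece belonging to the open Bruhat cell.

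Let $\KK$ be the fraction field of $\CC[[\ft]]$. By a \emph{generic} $\lambda$ we mean either a very general point of $\ft$ or the tautological $\KK$-point. We recall the following facts about finite length representations $\Pi,\Pi'$ of $M$ and generic $\lambda$; see \cite[\S IV]{Wal}.
\begin{enumerate}
\item[(G1)] The map $\eta:\Pi_\lambda\to rI_P(\Pi_\lambda)$ has a unique retraction. By Frobenius reciprocity this retraction corresponds to $\cJ_{\overline P|P}(\Pi,\lambda)$.
\item[(G2)] The map $\Hom(\Pi_\lambda,\Pi'_\lambda)\to\Hom(I_P\Pi_\lambda,I_P\Pi'_\lambda)$ is bijective.
\item[(G3)] The operators $\cJ_{P'|P}(\Pi,\lambda)$ are invertible and natural in $\Pi$. They are multiplicative along minimal galleries of parabolic subgroups.
\end{enumerate}
The first two hold because the split centre of $M$ separates the open cell from the other pieces in the geometric lemma. The excluded values of $\lambda$ depend only on cuspidal supports.

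\section{Poles of intertwining operators}\label{sec:poles}

\subsection{A geometric retraction}
In this subsection $(x,y)\in\fm(1)\times\fm(-1)$ is any commuting pair. Put
$$
\mathbf e=\eu(\fn^{x,y}(0)),\qquad d=\dim\fn^{x,y}(0).
$$
The polynomial $\mathbf e$ is nonzero, because $\fn^T=0$. Let $\eta:\cF[-2d_0]\to\Res\Ind\cF$ be the unit of \eqref{eq:adj}.

\begin{theorem}\label{thm:retraction}
There is a $\CC[\ft]$-linear map of degree $2d$, natural in $\cF\in\mathcal S(V_M)$,
$$
\mathbf j:X_T(\Res\Ind\cF)\longrightarrow X_T(\cF[-2d_0]),
$$
such that $\mathbf j\circ X_T(\eta)=\mathbf e$.
\end{theorem}
\begin{proof}
Put $\mathcal G=\varphi_{y\circ p}\widetilde\cF$. For a $T$-stable locally closed subset $S\subset\widetilde V$, write $\Gamma(S)=H_T^*(S,i_S^!\mathcal G)$. Consider
$$
Z=\{1\}\times(x+\fu(1))\ \subset\ Y=p^{-1}(x+\fu(1)).
$$
By (H2) and proper base change, $\Gamma(Y)=X_T(\Res\Ind\cF)$.

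The open chart $\Omega=\exp\fn(0)\times V_Q$ of $\widetilde V$ is a $T$-module. Its fixed locus is $V_M$, and its attracting set in the direction of $\fu$ is $\{1\}\times V_Q$. The restriction $\widetilde\cF|_\Omega$ is the pullback of $\cF$, so its hyperbolic restriction is $\cF[-2d_0]$. Applying (H2) on $\Omega$ gives $\Gamma(Z)=X_T(\cF[-2d_0])$.

The unit $\eta$ is obtained by applying $\Res\circ\, p_*$ to the Gysin map of the closed subset $\{1\}\times V_Q\subset\widetilde V$. Both identifications above are given by base change maps. Thus $X_T(\eta)$ is the Gysin map $\Gamma(Z)\to\Gamma(Y)$.

\smallskip
\emph{The support of $\mathcal G$.} On $\Omega$ the function is $(n,z)\mapsto\langle\Ad(n)^{-1}y,z\rangle$. If $n$ does not fix $y$, then $\Ad(n)^{-1}y-y$ is a nonzero element of $\fn(-1)=\fu(1)^*$. The function is then submersive along $\fu(1)$, and $\widetilde\cF$ is constant in these directions. Hence $\mathcal G|_\Omega$ is supported on $\exp\fn^y(0)\times V_Q$. It follows that $\Gamma(Y\cap\Omega)=\Gamma(Y^\circ)$, where
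$$
Y^\circ\simeq\{(\xi,v)\in\fn^y(0)\times\fu(1):e^{-\ad\xi}(x+v)\in V_Q\}.
$$
In these coordinates $Z=\{\xi=0\}$.

\smallskip
\emph{Equations for $Z$.} Choose a $T$-stable decomposition $\fn^y(0)=\fn^{x,y}(0)\oplus\mathfrak c$. Let $\kappa:Y^\circ\to\fn^{x,y}(0)$ send $(\xi,v)$ to the first component of $\xi$. We claim that $Z$ is open in $\kappa^{-1}(0)$. It suffices to show that
$$
\mathfrak c\times\fu(1)\longrightarrow V/V_Q\times\fu(1),\qquad(\xi,v)\longmapsto\bigl(e^{-\ad\xi}(x+v),v\bigr)
$$
is an immersion along $\xi=0$. This says that $[x+v,\xi]\notin V_Q$ for nonzero $\xi\in\mathfrak c$.

Grade $\fj$ by a cocharacter of $T$ which is positive on $\fn$. Let $\xi'\in\mathfrak c$ be the top component of $\xi$. Since $v$ has negative degrees, the component of $[x+v,\xi]$ in the degree of $\xi'$ is $[x,\xi']$. This is a nonzero element of $\fn(1)$, which proves the claim.

\smallskip
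\emph{The retraction.} Remove the closed set $\kappa^{-1}(0)\setminus Z$ from $Y^\circ$. We obtain a $T$-stable open neighbourhood $U$ of $Z$ such that $\kappa$ does not vanish on $U\setminus Z$. By (H3), $\mathbf e$ kills $\Gamma(U\setminus Z)$. It therefore kills the kernel and cokernel of $\Gamma(Z)\to\Gamma(U)$. The module $\Gamma(Z)$ is free by \eqref{eq:family}, so this map is injective.

For $a\in\Gamma(Y)$, let $\mathbf j(a)\in\Gamma(Z)$ be the unique preimage of $\mathbf e\cdot a|_U$. The set $U$ does not depend on $\cF$, so $\mathbf j$ is natural. The identity $\mathbf j\circ X_T(\eta)=\mathbf e$ holds by construction.
\end{proof}

\subsection{Application to representations}
The resulting bound applies to any irreducible representation.

\begin{corollary}\label{cor:bound}
Let $\pi=\pi_\cP\in\Rep_\sigma(M)$, and let $(x,y)$ be a commuting pair with $X^M_{x,y}(\cP)\ne0$. Then $\mathbf e(\lambda)\cJ_{\overline P|P}(\pi,\lambda)$ is holomorphic at $\lambda=0$.
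\end{corollary}
\begin{proof}
By \eqref{eq:adj}, the functors on modules form an adjoint triple
\begin{equation}\label{eq:triple}
(-\circ\Res)\ \dashv\ (-\circ\Ind)\ \dashv\ (-\circ\Res').
\end{equation}
The first corresponds to $I_P$. By uniqueness of adjoints, the second corresponds to the component of $r$ in $\Rep_\sigma(M)$, and the third to $I_{\overline P}$. These identifications respect the units.

Put $\Pi=E^M_\sigma(X^M_{x,y})$. Reduce $\mathbf j$ modulo the powers of the maximal ideal of $0\in\ft$, apply Hypothesis~\ref{hyp}(1), and extend by zero on the other components of $r$. This gives a map $rI_P(\Pi_\lambda)\to\Pi_\lambda$ over $\CC[[\ft]]$ whose composite with $\eta$ is $\mathbf e$. By (G1), it corresponds to $\mathbf e\,\cJ_{\overline P|P}(\Pi,\lambda)$.

This meromorphic operator is thus a formal power series at $0$, so it is holomorphic there. By naturality the same holds for the subquotient $\pi$ of $\Pi$.
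\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poles}]
For $P'=\overline P$, apply Corollary~\ref{cor:bound} to the pair \eqref{eq:pair} and use Lemma~\ref{lem:pair}(3). In general, factor $\cJ_{P'|P}$ along a minimal gallery. Each factor is induced from an operator between opposite parabolic subgroups of a larger Levi subgroup, and $L^\flat_{P'|P}$ factors in the same way. The last assertion follows from \eqref{eq:R}, since a pole of $L^\sharp_{P'|P}$ requires $\operatorname{Re}\mu_i(\lambda)\leq-1$ for some $i$.
\end{proof}

\section{Images of the normalized operators}\label{sec:image}

Return to the Arthur pair \eqref{eq:pair}, and assume that $L^\sharp_{\overline P|P}$ is finite at $\lambda_0$. Write $X=X^M_{x,y}$, and put
$$
m=\dim V_M^y,\qquad k=\dim\fu^y(1),\qquad o=\dim H^yx.
$$

\subsection{Degree bounds}

\begin{lemma}\label{lem:degrees}
There are natural isomorphisms
\begin{equation}\label{eq:thom}
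X(\Res\cF)\simeq H^*(i_x^!\varphi_y\cF)[2k],\qquad
X(\Res'\cF)\simeq H^*(i_x^*\varphi_y\cF)[-2k-2m].
\end{equation}
For a perverse sheaf $\cP$ on $V$, the space $X(\Res\cP)$ lies in degrees $\geq o-2k$, and $X(\Res'\cP)$ lies in degrees $\leq2m+2k-o$.
\end{lemma}
\begin{proof}
By (H2), $X(\Res\cF)$ is the cohomology of the $!$-restriction of $\varphi_y\cF$ to $x+\fu(1)$. This restriction is supported on the affine space $x+\fu^y(1)$. It has constant cohomology sheaves there, by Lemma~\ref{lem:pair}(1). Restriction to $x$ and the Thom isomorphism give the first formula.

The complex $\varphi_y\Res'\cF$ is locally constant on $V_M^y$ near $x$. Its costalk is therefore its stalk shifted by $[-2m]$. By (H2), the stalk is $H_c^*(x+\fu^y(1),\varphi_y\cF)$. This gives the second formula.

Finally, $\varphi_y\cP$ is perverse and $H^y$-equivariant. At a point of an orbit of dimension $o$, its costalk lies in degrees $\geq o$ and its stalk in degrees $\leq-o$.
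\end{proof}

\begin{lemma}\label{lem:member}
If $m_C(\cP)=0$, then $X(\Res\cP)$ lies in degrees $>o-2k$.
\end{lemma}
\begin{proof}
We compute the graded dimension of $X(\Res\cP)$ in a second way. In this proof, $\approx$ means isomorphism up to a shift independent of $\cP$.

Let $W=\fj^{f_1}(1)$. Then $x+W$ is a $T$-stable transversal slice to $C$, and $W^*=\fj^x(-1)$. Let $\cP_W$ be the restriction of $\cP$ to the slice, shifted to be perverse. Put $W_M=W\cap V_M$ and $W_Q=W\cap V_Q$. The action maps
$$
H\times(x+W)\to V,\qquad Q\times(x+W_Q)\to V_Q,\qquad H_M\times(x+W_M)\to V_M
$$
are smooth near $(1,x)$. By (H1), $\Res$ is a $!$-restriction followed by a $*$-restriction. Both commute with these smooth pullbacks up to shift. Hence $(\Res\cP)|_{x+W_M}\approx\Res(\cP_W)$ near $x$.

Let $\mu$ denote microlocalization at the origin of a vector space, that is, specialization followed by the Fourier--Sato transform \cite{KS}. The covector $y$ is generic for $M$, so $X(\Res\cP)\approx H^*(\mu\Res\cP_W)_y$.

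Specialization is a nearby cycle functor, so it commutes with $\Res=\Res'_{\overline P}$ by (H2). The Fourier--Sato transform exchanges $!$-direct image along a linear map with $*$-inverse image along its transpose. The annihilator of $W\cap(\fm\oplus\fn)$ in $W^*$ is $\fn^x(-1)$. Therefore
$$
X(\Res\cP)\approx H_c^*\bigl(y+\fn^x(-1),\,\mu\cP_W\bigr).
$$
Up to shift, $\mu\cP_W$ is the fibre at $x$ of the microlocalization of $\cP$ along $C$. It is thus equivariant for $Z_H(x)$. By Lemma~\ref{lem:pair}(1), we obtain $X(\Res\cP)\approx H^*(\mu\cP_W)_y$.

Now $\mu\cP_W$ is perverse on $W^*$, of generic rank $m_C(\cP)$. If this rank is zero, its stalks lie in degrees $>-\dim W$. For $\cP=\IC(C,1)$ it is the constant sheaf in degree $-\dim W$. So when $m_C(\cP)=0$, every degree of $X(\Res\cP)$ exceeds the degree of the line $X(\Res\IC(C,1))$. The latter is at least $o-2k$, by Lemma~\ref{lem:degrees}.
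\end{proof}

\subsection{Proof of Theorem~\ref{thm:image}}
Under the second adjunction in \eqref{eq:triple}, the map $\mathbf j$ corresponds to the composite
$$
\mathbf R_T:X_T(\Res\cF)\longrightarrow X_T(\Res\Ind\Res'\cF[2d_1])\xrightarrow{\ \mathbf j\ }X_T(\Res'\cF[2d_1-2d_0]).
$$
As a map to $X_T(\Res'\cF)$, it has degree $2(d_1+d-d_0)$. Let $\mathbf R$ be its value at $\lambda=0$. By the proof of Corollary~\ref{cor:bound}, Lemma~\ref{lem:pair}(3) and \eqref{eq:R}, the map $\mathbf R$ corresponds to a nonzero multiple of $R_{\overline P|P}(\Pi^M_\psi,\lambda_0)$.

The maps $\ad y:\fn(0)\to\fn(-1)$ and $\ad y:\fu(1)\to\fu(0)$ are transposes up to sign. Comparing their ranks gives $d_0-\dim\fn^y(0)=d_1-k$. Decompose the tangent space of $H^yx$ along $\fm$, $\fu$ and $\fn$. By Lemma~\ref{lem:pair},
$$
o=m+k+(\dim\fn^y(0)-d)=m+2k+d_0-d_1-d.
$$
Equivalently,
\begin{equation}\label{eq:match}
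(o-2k)+2(d_1+d-d_0)=2m+2k-o.
\end{equation}

Thus $\mathbf R$ sends the lowest possible degree of $X(\Res\cP)$ to the highest possible degree of $X(\Res'\cP)$. Its image is concentrated in one degree, which is the same for all perverse $\cP$. Morphisms of positive degree therefore act by zero on the image, and the image is semisimple. By Lemma~\ref{lem:member}, it vanishes at $\cP$ unless $m_C(\cP)>0$. This proves (1), since $\pi$ is a direct summand of $\Pi^M_\psi$.

In the situation of (2), the pair $(x,y)$ is rigid for $G$. The first isomorphism in \eqref{eq:thom} reads $X\circ\Res\simeq X_{x,y}$. Together with \eqref{eq:packet}, this gives the asserted isomorphism of representations.

Moreover, $X_T(\Res\cP)$ and $X_T(\Res'\cP)$ are then free $\CC[\ft]$-modules generated in the degrees $o-2k$ and $2m+2k-o$. By \eqref{eq:match}, $\mathbf R_T$ is a constant matrix in these generators. It is invertible over $\KK$ by (G3), so $\mathbf R$ is invertible.\qed

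\begin{corollary}\label{cor:invertible}
For all $P'$, the operator $R_{P'|P}(\Pi^M_\psi,\lambda)$ is holomorphic and invertible at $\lambda=0$.
\end{corollary}
\begin{proof}
Factor along a minimal gallery and apply Theorem~\ref{thm:image}(2) to each factor.
\end{proof}

\section{The local intertwining relation}\label{sec:lir}

In this section $\sigma=\nu$, and we abbreviate $E=E^M_\nu$. Fix $u\in H$ normalizing $T$. Let $w$ be the corresponding element of $N_G(M)/M$, and put $P'=w^{-1}Pw$.

Choose a representative $\widetilde w$ on each pure inner form containing $P$. Let
$$
\ell(w):I_{P'}(\pi_\lambda)\longrightarrow I_P((\widetilde w\pi)_{w\lambda})
$$
be left translation by $\widetilde w$. On the quasi-split form we use the Langlands--Shelstad representative and include in $\ell(w)$ the inverse of the Langlands constant, as in \cite[\S2.3]{Art13}. These choices do not depend on $\psi$.

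\subsection{Extension to the Weyl element}
A \emph{block} of $\Rep_\nu(M)$ is an equivalence class of irreducibles for the relation generated by nonsplit extensions. The blocks are the fibres of the cuspidal support map, because the completed Bernstein centre at a cuspidal support is a local ring.

\begin{lemma}\label{lem:theta}
There is a natural isomorphism $\theta:\widetilde wE(X)\to E(u_*X)$ for $X\in\Mod(V_M)$. On semisimple modules it is unique up to one scalar for each block.
\end{lemma}
\begin{proof}
For generic real $\lambda$, the varieties and groups of $G$ and $M$ at $\nu+\lambda$ coincide, and $\Res$ is the identity. By (G3) and Hypothesis~\ref{hyp},
$$
I_P((\widetilde wEX)_{w\lambda})\simeq I_P((EX)_\lambda)\simeq E^G_{\nu+\lambda}(X)\simeq E^G_{\nu+w\lambda}(u_*X)\simeq I_P(E(u_*X)_{w\lambda}),
$$
naturally in $X$. Now (G2) gives $\theta$.

Two choices of $\theta$ differ by an automorphism of the identity functor. Such an automorphism acts by the same scalar on two irreducibles that have a nonsplit extension.
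\end{proof}

Suppose that $\psi$ has infinitesimal parameter $\chi_\nu$ and is centralized by $u$. Then $u$ fixes $(x,y)$, so transport of structure gives an isomorphism $u_*X^M_{x,y}\to X^M_{x,y}$. Multiply it by $\det(u\mid\mathcal Q^T)$, where $\mathcal Q^T$ is the Hessian space \eqref{eq:hess} for $M$. Call the result $\alpha_u$; it extends the normalized action to $u$.

The map $E(\alpha_u)\theta:\widetilde w\Pi^M_\psi\to\Pi_\psi^M$ is the extension of the packet to $w$. Define
$$
R_P(u,\psi)=I_P(E(\alpha_u)\theta)\circ\ell(w)\circ R_{P'|P}(\Pi^M_\psi,0).
$$
Let $\psi_\Delta(w',g_1,g_2)=\psi(w',g_1,g_1)$. This is the tempered parameter with the same infinitesimal parameter as $\psi$, and $u$ centralizes it too.

\begin{theorem}\label{thm:lirfull}
One can choose $\theta$ so that the following holds simultaneously for all Arthur parameters $\psi$ of $M$ that have infinitesimal parameter $\chi_\nu$ and are centralized by $u$.
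\begin{enumerate}
\item Under the isomorphism $I_P(\Pi_\psi^M)\simeq\Pi^G_\psi$ given by \eqref{eq:thom}, the operator $R_P(u,\psi)$ is the normalized action of $u$.
\item Suppose that the members of $\Pi^M_{\psi_\Delta}$ and $\Pi^G_{\psi_\Delta}$ with trivial enhancement are generic for the chosen Whittaker datum. Suppose also that Shahidi's local factors for the first of these, $\pi_0$, equal those of its parameter. Then $\theta:\widetilde w\pi_0\to\pi_0$ preserves the Whittaker functional.
\end{enumerate}
\end{theorem}

By Lemma~\ref{lem:theta}, the property in (2) determines $\theta$ on all irreducibles with the cuspidal support of $\pi_0$. Taking traces in (1) gives the familiar form of the relation,
$$
\operatorname{tr}\bigl(R_P(u,\psi)\,I_P(\Pi^M_\psi,f)\bigr)=\sum_{\pi}\langle u,\pi\rangle\operatorname{tr}\pi(f).
$$
Here $\pi$ runs over the packet of $G$, and $\langle u,\pi\rangle$ is the trace of $u$ on the multiplicity space of $\pi$.

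\subsection{A geometric intertwining operator}
For $\cF\in\mathcal S(V)$, consider the Gysin map $g_P:i_{V_M}^!\cF\to\Res_P\cF$. Its cone is a direct image from $V_Q\setminus V_M$. By (H3), the cone is killed by the $H_M$-equivariant Euler class of $\fu(1)$. After inverting this class and its analogue for $P'$, we obtain a natural isomorphism
$$
\loc=g_{P'}g_P^{-1}:\Res_P\cF\longrightarrow\Res_{P'}\cF.
$$
For every $X\in\Mod(V_M)$ these classes act invertibly on $X\otimes\KK$. Indeed, each acts as a nonzero scalar plus a nilpotent operator.

Conjugation by $u$ and the $H$-equivariance of $\cF$ identify $X\circ\Res_{P'}$ with $(u_*X)\circ\Res_P$. Composing this identification with $\loc$ and applying Hypothesis~\ref{hyp}, we get an isomorphism over $\KK$,
$$
\mathcal U:I_P((EX)_\lambda)\longrightarrow I_P(E(u_*X)_{w\lambda}).
$$
It is natural in $X$ and does not involve $\psi$.

\begin{lemma}\label{lem:compare}
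For each block there is $c\in\KK^\times$ such that
$$
I_P(\theta)\circ\ell(w)\circ\cJ_{P'|P}(EX,\lambda)=c\,\mathcal U
$$
for all semisimple $X$ in the block.
\end{lemma}
\begin{proof}
Both $\mathcal U$ and the left side are natural isomorphisms. By (G2), their ratio is induced by an element of $\End(X)\otimes\KK$, natural in $X$. It is a scalar for simple $X$. A nonsplit extension of two distinct simple modules has only scalar endomorphisms, so the scalars agree throughout a block.
\end{proof}

\subsection{Three signs}
Let $\fn',\fu'$ be the nilradicals in $\fj$ attached to $P'$. Put $\fu_w=\fu\cap\fn'$ and $\fn_w=\fn\cap\fu'$; these spaces are dual to each other. Set
$$
n_1=\dim\fu_w(1),\qquad n_2=\dim\fu_w^y(1),\qquad n_3=\dim\fn_w^x(-1).
$$
The number $n_1$ depends only on $\nu$ and $w$. The other two depend on $\psi$.

\begin{lemma}\label{lem:geomsign}
On $X^M_{x,y}$, the operator $I_P(E(\alpha_u))\circ\mathcal U$ is regular at $\lambda=0$. Its value there is $(-1)^{n_1+n_3}$ times the normalized action of $u$ on $\Pi^G_\psi$.
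\end{lemma}
\begin{proof}
The equivariant form of \eqref{eq:thom} is a Thom isomorphism
$$
t_P:X_T(\Res_P\cF)\longrightarrow H_T^*(i_x^!\varphi_y\cF)[2k].
$$
Its composite with the Gysin map of $\{x\}\subset x+\fu^y(1)$ is multiplication by $\eu(\fu^y(1))$.

The map induced by $g_P$ is the base change map $\varphi_yi_{V_M}^!\to i_{V_M}^!\varphi_y$ followed by this Gysin map. The base change map does not depend on $P$. Hence
$$
t_{P'}\circ\loc\circ\,t_P^{-1}=\frac{\eu(\fu'^{\,y}(1))}{\eu(\fu^y(1))}=\frac{\eu(\fn_w^y(1))}{\eu(\fu_w^y(1))}=(-1)^{n_2}.
$$
For the last equality, note that opposite $T$-weight spaces of $\fj$ are dual, and hence isomorphic, as $\SL_2\times\SL_2$-modules.

The element $u$ acts holomorphically, so it preserves Thom classes. With unnormalized actions on both sides, the value at $0$ is therefore $(-1)^{n_2}u$.

Normalizing both actions multiplies this by the determinant of $u$ on $\mathcal Q/\mathcal Q^T$. In that quadratic space, the part $\mathcal Q_\fu$ coming from $\fu$ is maximal isotropic, and $u^{-1}\mathcal Q_\fu=\mathcal Q_{\fu'}$. The determinant of an orthogonal transformation is determined by the relative position of a maximal isotropic subspace and its image. Here it equals $-1$ raised to the power
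$$
\dim\mathcal Q_\fu/(\mathcal Q_\fu\cap\mathcal Q_{\fu'})=\dim\,[\fu_w(0),x]/\fu_w^y(1)=n_1-n_3-n_2.
$$
We used that $\fn_w^x(-1)$ is the annihilator of $[\fu_w(0),x]$. The product of the two signs is $(-1)^{n_1+n_3}$.
\end{proof}

Let $\gamma(\lambda)$ be the $\gamma$-factor at $s=0$ of $\phi_{\psi,\lambda}$ on $N=\fn_P^\vee\cap\fn^\vee_{\overline{P'}}$. It depends only on the infinitesimal parameter $\chi_{\nu+\lambda}$.

\begin{lemma}\label{lem:Lsign}
We have $R_{P'|P}=\mathcal L(\lambda)\gamma(\lambda)\cJ_{P'|P}$, where $\mathcal L$ is holomorphic at $0$ and $\mathcal L(0)=(-1)^{n_3}$.
\end{lemma}
\begin{proof}
By \eqref{eq:R}, $\mathcal L(\lambda)=L(1,N)/L(1,N^*)$, with both factors taken for $\phi_{\psi,\lambda}$. Explicitly,
$$
\mathcal L(\lambda)=\prod_i\prod_{j=0}^{b_i}
\frac{L(1+\frac{a_i-b_i}2+j+\mu_i(\lambda),\rho_i)}{L(1+\frac{a_i-b_i}2+j-\mu_i(\lambda),\rho_i^\vee)}.
$$
A numerator is singular at $0$ exactly when its denominator is. This happens when $\rho_i$ is trivial and $1+(a_i-b_i)/2+j=0$. There are $n_3$ such terms, and each quotient is holomorphic with value $-1$ at $0$.

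Since $u$ centralizes $\psi$, it identifies $\fn^\vee_{P'}$ with $\fn_P^\vee$ as representations of $\psi$. Cancelling their intersection gives $N\simeq N^*$. So the remaining numerators and denominators have the same product at $\lambda=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lirfull}}
Start with any $\theta$. Consider the part of $\Pi^M_\psi$ in a given block, and suppose that it is nonzero. By Lemmas~\ref{lem:compare} and~\ref{lem:Lsign}, on this part $R_P(u,\psi)$ is the value at $0$ of
$$
\mathcal L(\lambda)\,\gamma(\lambda)\,c(\lambda)\cdot I_P(E(\alpha_u))\circ\mathcal U.
$$
By Corollary~\ref{cor:invertible} and Lemma~\ref{lem:geomsign}, the product $\gamma c$ is a unit in $\CC[[\ft]]$. The two occurrences of $(-1)^{n_3}$ cancel, and we obtain
$$
R_P(u,\psi)=(-1)^{n_1}(\gamma c)(0)\cdot u.
$$
None of $n_1$, $\gamma$ and $c$ depends on $\psi$. Dividing $\theta$ by this scalar on each block that meets one of the packets proves (1).

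For (2), apply (1) to $\psi_\Delta$. The representation $\pi_0$ corresponds to the constant sheaf, on which $\alpha_u$ is the identity. So the normalized operator on $I_P(\pi_0)$ formed with $\theta$ acts as $1$ on the constituent with trivial enhancement, which is the generic one.

By Shahidi's theorem on local coefficients, the same is true of the operator formed with the Whittaker-normalized map $\widetilde w\pi_0\to\pi_0$; see \cite[Theorem~3.5]{Sha} and \cite[Theorem~2.5.1]{Art13}. The two maps are proportional, so they are equal.\qed

\begin{example}
Take $M=\GL_2\times\GL_2\subset\GL_4$, with $w$ exchanging the factors. For $\mathrm{St}\otimes\mathrm{St}$ we have $(n_1,n_2,n_3)=(1,1,0)$. For $\mathbf1\otimes\mathbf1$, which lies in the same block, we have $(1,0,1)$. The operator normalized by $\gamma$ alone acts as $+1$ on $\mathrm{St}\times\mathrm{St}$ and as $-1$ on $\mathbf1\times\mathbf1$. The factor $\mathcal L(0)$ in Arthur's normalization removes this sign.
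\end{example}

\section{Unipotent packets of unramified groups}\label{sec:unip}

\begin{proposition}\label{prop:unip}
Let $G$ be simple, adjoint and unramified, and let $\tau$ be unramified. Then Hypothesis~\ref{hyp} holds for Lusztig's correspondence for unipotent representations of the inner forms of $G$ and their Levi subgroups. If $G$ is split, the assumptions of Theorem~\ref{thm:lirfull}\textup{(2)} hold as well.
\end{proposition}
\begin{proof}
The group $J$ is connected, and $J_M=Z_J(T)$ is a Levi subgroup of it. Let $\CC^\times$ act on $\fj$ with weight $-1$, and let $\mathbf r$ be the corresponding equivariant parameter. Then $V$ is the fixed space of $(\sigma,1)$.

Let $K$ be the direct sum of the generalized Springer sheaves on the nilpotent cone of $\fj$, one for each cuspidal datum. Define $K_M$ in the same way for $\fm$. We use three known results.
\begin{enumerate}
\item[(a)] The algebra $\HH=\End^*_{J\times\CC^\times}(K)$ is a direct sum of graded Hecke algebras. Parabolic induction of sheaves takes each generalized Springer sheaf on $\fm$ to the one on $\fj$ with the same cuspidal datum. It induces the standard inclusion of graded Hecke algebras \cite{LusII,SolN}.
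\item[(b)] The category of finite length unipotent representations with bounded part $\tau$ is equivalent to that of finite-dimensional $\HH/(\mathbf r-1)$-modules with real central character. The same holds for Levi subgroups. These equivalences respect unramified twists and carry $I_P$ to $\HH\otimes_{\HH_M}-$. The Langlands correspondence is defined through them \cite{Lus89,BM,Lus95,Lus02,SolLLC,AO}.
\item[(c)] Localize the $H\times\CC^\times$-equivariant category at $(\sigma,1)$. Then $i_V^!K$ becomes isomorphic to a semisimple complex $K_\sigma$ in which every simple equivariant perverse sheaf on $V$ occurs. The completions of $\HH$ and $\End^*_{H\times\CC^\times}(K_\sigma)$ at $(\sigma,1)$ agree. The simple module labelled by $\cP$ is the multiplicity space of $\cP$ in $K_\sigma$ \cite[\S8]{LusII}, \cite[Theorem~A]{SolKL}.
\end{enumerate}
We induce sheaves from $\fm\oplus\fu$ and use $V=\fj(1)$. The convention of \cite{SolKL} uses $\fm\oplus\fn$ and $\fj(-1)$. Conjugation with respect to a compact form of $J$ interchanges the two conventions and preserves parameters and enhancements.

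The torus generated by $(\sigma,1)$ acts trivially on $V$. Translation by $(\sigma,1)$ therefore identifies the finite length modules over the completed algebra in (c) on which $\mathbf r=1$ with $\Mod(V)$. We thus obtain $E^G_\sigma$ by sending $X$ to the representation attached in (b) to the $\HH$-module $X(i_V^!K)$. Define $E^M_\sigma$ in the same way.

These equivalences take $L_\cP$ to $\pi_\cP$ by (c). Twisting an $\HH_M$-module translates the polynomial generators along $\ft$. This is the operation induced by $J_M\times T\to J_M$, which gives Hypothesis~\ref{hyp}(1). Property (2) follows from the $J$-equivariance of $K$.

For (3), let $\Res_\fj$ be hyperbolic restriction from $\fj$ to $\fm$ along $\fm\oplus\fu$. Up to shift it is right adjoint to parabolic induction of sheaves. The complex $\Res_\fj K$ is semisimple, so it is a sum of shifts of summands of $K_M$. By Yoneda's lemma, adjunction and (a),
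$$
X(i_{V_M}^!\Res_\fj K)=\Hom^*(K_M,\Res_\fj K)\otimes_{\HH_M}X(i_{V_M}^!K_M)=\HH\otimes_{\HH_M}X(i_{V_M}^!K_M).
$$
The complex $i^!_{V_M}\Res_\fj K$ is the direct image of the $!$-restriction of $K$ to $V_M\oplus\fu$. The complex $\Res(i_V^!K)$ is the same direct image formed with $V_M\oplus\fu(1)$. By (H3), the cone of the Gysin map between them is killed by $\eu(\fu/\fu(1))$, which is invertible at $(\sigma,1)$. The induced module is therefore $(X\circ\Res)(i_V^!K)$, as required.

If $G$ is split, the member of an unramified tempered packet with trivial enhancement is Iwahori-spherical and generic \cite{Ree}. Its Shahidi factors are those of its parameter \cite[\S3]{Sha}. This proves the last assertion.
\end{proof}

\begin{remark}
Sections~\ref{sec:poles}--\ref{sec:lir} allow ramified $\tau$ and disconnected $J$. Equivalences of the kind in Hypothesis~\ref{hyp} are also known for classical groups and for principal series of quasi-split groups \cite[Theorem~E]{SolKL}. We have checked their compatibility with induction only in the setting of Proposition~\ref{prop:unip}. Outside that setting our theorems remain conditional.
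\end{remark}

\begin{thebibliography}{CHLLRX}
\bibitem[ABV]{ABV} J. Adams, D. Barbasch, D. Vogan, \emph{The Langlands classification and irreducible characters for real reductive groups}, Birkh\"auser, 1992.
\bibitem[AO]{AO} J. Antor, E. Okada, \emph{A microlocal description of Aubert--Zelevinsky duality on unipotent $L$-parameters}, arXiv:2605.06180.
\bibitem[Ar1]{Art89} J. Arthur, \emph{Unipotent automorphic representations: conjectures}, Ast\'erisque 171--172 (1989).
\bibitem[Ar2]{Art13} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloquium Publications 61, 2013.
\bibitem[AGIKMS]{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez, S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-packets of classical groups}, arXiv:2410.13504.
\bibitem[AKMS]{AKMS} H. Atobe, T. Kaletha, A. M\'inguez, S. W. Shin, \emph{The local intertwining relation for inner forms of $\GL_N$}, arXiv:2611.31683.
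\bibitem[BM]{BM} D. Barbasch, A. Moy, \emph{Reduction to real infinitesimal character in affine Hecke algebras}, J. Amer. Math. Soc. 6 (1993).
\bibitem[Br]{Bra} T. Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).
\bibitem[CS]{CS} W. Casselman, F. Shahidi, \emph{On irreducibility of standard modules for generic representations}, Ann. Sci. \'Ec. Norm. Sup\'er. 31 (1998).
\bibitem[CG]{CG} N. Chriss, V. Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.
\bibitem[CO]{CO} D. Ciubotaru, E. Okada, \emph{Microlocal Arthur packets as a quasi-canonical basis of stable distributions}, arXiv:2610.16931.
\bibitem[CFMMX]{CFMMX} C. Cunningham, A. Fiori, A. Moussaoui, J. Mracek, B. Xu, \emph{Arthur packets for $p$-adic groups by way of microlocal vanishing cycles of perverse sheaves, with examples}, Mem. Amer. Math. Soc. 276 (2022).
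\bibitem[CHLLRX]{CHLLRX} C. Cunningham, A. Hazeltine, B. Liu, C.-H. Lo, M. Ray, B. Xu, \emph{Geometrization of Kottwitz--Shelstad transfer and Vogan's conjecture on local Arthur packets}, with appendices by J. Sch\"urmann, arXiv:2611.03342.
\bibitem[Dr]{Dro} J. Droschl, \emph{Generalized Jantzen filtration, hyperbolic restriction, and characteristic cycles}, arXiv:2608.29312.
\bibitem[KS]{KS} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.
\bibitem[KL]{KL} D. Kazhdan, G. Lusztig, \emph{Proof of the Deligne--Langlands conjecture for Hecke algebras}, Invent. Math. 87 (1987).
\bibitem[L1]{Lus89} G. Lusztig, \emph{Affine Hecke algebras and their graded version}, J. Amer. Math. Soc. 2 (1989).
\bibitem[L2]{LusII} G. Lusztig, \emph{Cuspidal local systems and graded Hecke algebras, II}, CMS Conf. Proc. 16 (1995).
\bibitem[L3]{Lus95} G. Lusztig, \emph{Classification of unipotent representations of simple $p$-adic groups}, Int. Math. Res. Not. (1995).
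\bibitem[L4]{Lus02} G. Lusztig, \emph{Classification of unipotent representations of simple $p$-adic groups, II}, Represent. Theory 6 (2002).
\bibitem[MO]{MO} D. Maulik, A. Okounkov, \emph{Quantum groups and quantum cohomology}, Ast\'erisque 408 (2019).
\bibitem[M1]{Moe10} C. M\oe glin, \emph{Holomorphie des op\'erateurs d'entrelacement normalis\'es \`a l'aide des param\`etres d'Arthur}, Canad. J. Math. 62 (2010).
\bibitem[M2]{Moe11} C. M\oe glin, \emph{Image des op\'erateurs d'entrelacements normalis\'es et p\^oles des s\'eries d'Eisenstein}, Adv. Math. 228 (2011).
\bibitem[MW]{MW} C. M\oe glin, J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 22 (1989).
\bibitem[Na]{Nak} H. Nakajima, \emph{Lectures on perverse sheaves on instanton moduli spaces}, IAS/Park City Math. Ser. 24 (2017).
\bibitem[Re]{Ree} M. Reeder, \emph{Whittaker models and unipotent representations of $p$-adic groups}, Math. Ann. 308 (1997).
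\bibitem[Ri]{Ric} T. Richarz, \emph{Spaces with $\mathbb G_m$-action, hyperbolic localization and nearby cycles}, J. Algebraic Geom. 28 (2019).
\bibitem[Sh]{Sha} F. Shahidi, \emph{A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups}, Ann. of Math. 132 (1990).
\bibitem[S1]{SolLLC} M. Solleveld, \emph{A local Langlands correspondence for unipotent representations}, Amer. J. Math. 145 (2023).
\bibitem[S2]{SolN} M. Solleveld, \emph{Graded Hecke algebras and equivariant constructible sheaves on the nilpotent cone}, arXiv:2205.07490.
\bibitem[S3]{SolKL} M. Solleveld, \emph{Graded Hecke algebras, constructible sheaves and the $p$-adic Kazhdan--Lusztig conjecture}, arXiv:2106.03196.
\bibitem[Vo]{Vog} D. Vogan, \emph{The local Langlands conjecture}, Contemp. Math. 145 (1993).
\bibitem[Wa]{Wal} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques, d'apr\`es Harish-Chandra}, J. Inst. Math. Jussieu 2 (2003).
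\end{thebibliography}

\end{document}
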